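\documentclass[11pt, reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.13in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sW}{\mathscr W}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf The singularity of the free energy for high-dimensional percolation and the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

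\begin{document}
\maketitle

\begin{abstract}
We prove a two-point version of the differential inequality of Duminil-Copin and Tassion which counts only those pivotal edges that lie outside a prescribed finite set. Using this inequality, and a parallel argument for the Ising model, we obtain the following.
\begin{enumerate}
\item For percolation on any unimodular transitive graph satisfying the triangle condition, the number of clusters per vertex is twice but not three times differentiable at $p_c$, and its singular part has order exactly $(p-p_c)^3$ above $p_c$. On $\Z^d$ with $d\geq 11$ this proves the singularity postulated by Sykes and Essam in 1964, identifies the exponent $\alpha=-1$, and establishes the scaling relation $2-\alpha=\gamma+2\beta$.
\item For every $d\geq5$, the free energy of the nearest-neighbour Ising model on $\Z^d$ in zero field is not twice differentiable at $\beta_c$, and its singular part has order exactly $(\beta-\beta_c)^2$ above $\beta_c$.
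\end{enumerate}
\end{abstract}

\section{Introduction}

In thermodynamics, a phase transition is by definition a \emph{singularity of the free energy}. In percolation the part of the free energy is played by the number of clusters per vertex,
\[
\kappa(p)=\bE_p\bigl[|K|^{-1}\bigr],
\]
where $K$ is the cluster of the origin. Sykes and Essam \cite{SE} based their derivation of exact critical probabilities on the assumption that $\kappa$ has exactly one singularity, located at $p_c$. The more precise form of this conjecture is that $\kappa$ is twice but not three times differentiable at $p_c$; see \cite[Chapter 9]{KestenBook} and \cite[Chapters 4 and 9]{Grimmett}.

Much is known about the \emph{regularity} of $\kappa$ on $\Z^d$. It is analytic below $p_c$ by the work of Kesten \cite{Kesten81} together with the sharpness of the phase transition, and above $p_c$ by that of Georgakopoulos and Panagiotis \cite{GP}. It is continuously differentiable everywhere \cite{AKN}, and twice so when $d=2$ \cite{KestenBook}. The existence of a singularity has been much harder to establish. It can be checked by hand on trees, and is the subject of a preprint of Zhang \cite{Zhang} for site percolation on the triangular lattice, but we know of no proof for $\Z^d$ in any dimension $d\geq2$. The closest earlier result is that of Yang and Zhang \cite{YZ}, who showed that for each $n$ the $n$th \emph{left} derivative of $\kappa$ at $p_c$ is finite when $d$ is large enough.

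This is in contrast with the exponents $\beta$, $\gamma$, $\delta$ and $\Delta$, which are tightly constrained by differential inequalities \cite{AB,AN,Hutchcroft} and have long been known in high dimensions \cite{BA,HS}. Those exponents are read off from the leading behaviour of some quantity. The singular part of $\kappa$ is instead hidden beneath a regular background, and estimates that hold only up to multiplicative constants do not detect it.

\medskip
\textbf{The new inequality.} We separate the singular part from the background according to the \emph{location} of the pivotal edges that produce it. Consider percolation on a transitive graph, and write $K_y$ for the cluster of $y$, $\theta(p)=\bP_p(y\conn\infty)$, and $\tau(x,y)=\bP_{p_c}(x\conn y)$. Given a finite set of vertices $\Lambda$, let $N^\Lambda_y$ be the number of oriented edges $(u,v)$ such that $u\in K_y$, $v\notin\Lambda$ and $v\conn\infty$, and set
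\[
F^\Lambda_{xy}(p)=\bE_p\bigl[N_y^\Lambda\,\one(x\conn\infty,\ y\nconn\infty)\bigr].
\]
Thus $F^\Lambda_{xy}(p)/(1-p)$ is the rate at which, as $p$ increases, $y$ follows $x$ into an infinite cluster by attaching to it outside $\Lambda$.

\begin{prop}\label{prop:main}
Let $G$ be an infinite, connected, locally finite, transitive graph. Then
\begin{equation}\label{eq:main}
p_c\,F^\Lambda_{xy}(p)\geq\theta(p)-\sum_{z\in\Lambda}\tau(y,z)\,\bP_p(x\conn\infty,\ z\conn\infty)
\end{equation}
for every $p_c<p<1$, all vertices $x$ and $y$, and every finite set $\Lambda$ containing $y$.
\end{prop}

The proof adapts the argument of Duminil-Copin and Tassion \cite{DCT}. What matters is that the two-point function in \eqref{eq:main} is the \emph{critical} one. In high dimensions, and for $x$ and $y$ well separated, the right hand side is therefore of order $\theta(p)$ as $p\downarrow p_c$, with a constant that does not depend on $\Lambda$. The background, by contrast, is given by convergent sums, to which edges outside a large set $\Lambda$ contribute arbitrarily little. The two cannot cancel.

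\subsection{The free energy of percolation}

Let $G=(V,E)$ be an infinite, connected, locally finite, simple, transitive graph with a root vertex $o$. We write $\bP_p$ and $\bE_p$ for the law and expectation of Bernoulli bond percolation on $G$, and interpret $|K|^{-1}$ as $0$ when $K=K_o$ is infinite. We call $G$ \textbf{unimodular} if it satisfies the \textbf{mass-transport principle} $\sum_vf(o,v)=\sum_vf(v,o)$ for every diagonally invariant $f:V^2\to[0,\infty]$; all Cayley graphs are unimodular. The \textbf{triangle condition} of Aizenman and Newman \cite{AN} is that $\nabla(o,o)<\infty$, where
\[
\nabla(x,y)=\sum_{u,v\in V}\tau(x,u)\tau(u,v)\tau(v,y).
\]

\begin{thm}\label{thm:perc}
Suppose that $G$ is unimodular and satisfies the triangle condition. Then there exist a polynomial $P$ of degree at most three and positive constants $c$ and $C$ such that the following hold.
\begin{enumerate}
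\item $\kappa(p)-P(p)=o\bigl((p_c-p)^3\bigr)$ as $p\uparrow p_c$.
\item For all $p>p_c$ sufficiently close to $p_c$,
\[
c(p-p_c)^3\leq\kappa(p)-P(p)\leq C(p-p_c)^3.
\]
\item $\kappa$ is twice but not three times differentiable at $p_c$.
\end{enumerate}
\end{thm}

The triangle condition holds on $\Z^d$ for $d\geq11$ and on sufficiently spread-out lattices for $d>6$ \cite{HS,FvdH}. Together with the analyticity results above, Theorem~\ref{thm:perc} shows that $p_c$ is the unique singularity of $\kappa$ in $(0,1)$ on $\Z^d$ for $d\geq11$, as Sykes and Essam assumed. The triangle condition also holds on nonamenable hyperbolic graphs \cite{HutchHyp} and, according to the recent preprint \cite{OAI}, on every nonamenable transitive graph. Our proof needs no small parameter and so covers all unimodular graphs of these kinds.

The exponent $\alpha$ is defined by the requirement that the singular part of $\kappa$ has order $|p-p_c|^{2-\alpha}$. In this sense Theorem~\ref{thm:perc} says that $\alpha=-1$. Since $\beta=\gamma=1$ and $\delta=2$ under the same hypotheses, we obtain the scaling relation
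\[
2-\alpha=\gamma+2\beta=\beta(\delta+1),
\]
which completes the relations between $\beta,\gamma,\delta$ and $\Delta$ discussed in \cite{Hutchcroft} in the mean-field case.

\subsection{The Ising model}

The same mechanism operates in the random cluster model with $q=2$, one derivative earlier. We state the result for the Ising model, whose free energy differs from that of the random cluster model by an analytic function. Let $V_n=\{-n,\dots,n\}^d$ and, with $\beta$ now denoting inverse temperature, let
\[
\psi(\beta)=\lim_{n\to\infty}\frac1{|V_n|}\log\sum_{\sigma\in\{\pm1\}^{V_n}}\exp\Bigl[\beta\sum_{\{u,v\}\subseteq V_n,\ u\sim v}\sigma_u\sigma_v\Bigr].
\]
This function is analytic below $\beta_c$ \cite{Ott}. For $d\geq5$, Sokal \cite{Sokal} proved that the specific heat $\psi''$ stays bounded as $\beta\uparrow\beta_c$, so that there is no divergence to reveal the transition. Landau theory predicts a finite jump.

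\begin{thm}\label{thm:ising}
Let $d\geq5$. There exist a polynomial $P$ of degree at most two and positive constants $c$ and $C$ such that $\psi(\beta)-P(\beta)=o\bigl((\beta_c-\beta)^2\bigr)$ as $\beta\uparrow\beta_c$, while
\[
c(\beta-\beta_c)^2\leq\psi(\beta)-P(\beta)\leq C(\beta-\beta_c)^2
\]
for all $\beta>\beta_c$ sufficiently close to $\beta_c$. In particular, $\psi$ is not twice differentiable at $\beta_c$.
\end{thm}

In neither theorem do we show that the constants $c$ and $C$ can be taken arbitrarily close to one another. Our method also says nothing at or below the upper critical dimension, where the sums defining the background are expected to diverge.

\section{Background}

Throughout Sections 2--4, $G$ is an infinite, connected, locally finite, simple, transitive graph. An oriented edge is written $e=(e^-,e^+)$. We write $\tau_p(x,y)=\bP_p(x\conn y)$, and $\tau^H_p(x,y)$ for the same probability in the subgraph induced by $H\subseteq V$.

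\subsection{Basic tools}

In the \textbf{monotone coupling} $\P$, the edges carry independent uniform labels $U_e\in[0,1]$ and $\omega_p=\{e:U_e\leq p\}$. We use the BK inequality, which bounds the probability that several events have disjoint witnesses by the product of their probabilities. By Reimer's theorem \cite{Reimer} it holds on any finite product space, so that the events may refer to $\omega_p$ for different values of $p$. It extends to connection events on $G$, including connections to infinity, by monotone approximation.

The susceptibility $\chi(p)=\bE_p|K|$ is finite for $p<p_c$ \cite{AB,DCT} and diverges as $p\uparrow p_c$ \cite{AN}, and $\theta(p)\geq p-p_c$ for $p\geq p_c$ \cite{DCT}. The Harris inequality gives
\begin{equation}\label{eq:shift}
\tau(u,w)\geq p_c\,\tau(v,w)\qquad\text{whenever }u\sim v,
\end{equation}
which lets us move a vertex of a diagram by a bounded distance at the cost of a constant factor.

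Let $d_p$ be the graph distance in $\omega_p$. Given $\omega_p$ with $p\geq p_c$, an open path of length at most $\ell$ is also open in $\omega_{p_c}$ with probability at least $(p_c/p)^\ell$. Hence
\begin{equation}\label{eq:thin}
\P\bigl(d_p(u,v)\leq\ell\bigr)\leq(p/p_c)^\ell\,\tau(u,v).
\end{equation}

\subsection{Consequences of the triangle condition}

For the rest of this section we assume the hypotheses of Theorem~\ref{thm:perc}. Then $p_c<1$, and it is known \cite{BA,Schonmann,HutchTri} that
\begin{equation}\label{eq:MF}
\theta(p)\leq C(p-p_c)\quad\text{for }p\geq p_c\qquad\text{and}\qquad\bP_{p_c}(|K|\geq n)\leq Cn^{-1/2}\quad\text{for }n>0.
\end{equation}
Moreover, $\nabla(x,y)\to0$ as the distance between $x$ and $y$ tends to infinity, by a theorem of Kozma \cite{Kozma}.

Let $\Gamma_p(\ell)$ be the supremum, over subgraphs $H$ of $G$ and vertices $v$, of the probability that some vertex has distance exactly $\ell$ from $v$ in $\omega_p\cap H$. The next lemma is due to Kozma and Nachmias \cite{KN}, and we recall their short proof.

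\begin{lemma}\label{lem:KN}
There is a constant $C$ such that $\Gamma_p(\ell)\leq C(p/p_c)^\ell/\ell$ for all $p\geq p_c$ and $\ell\geq1$.
\end{lemma}

\begin{proof}
A geodesic of $\omega_p\cap H$ that is open in $\omega_{p_c}$ is a geodesic of $\omega_{p_c}\cap H$, so it suffices to take $p=p_c$. If the cluster of $v$ reaches distance $3r$ and has at most $\lambda r^2$ vertices, there is a first $j\in[r,2r]$ for which the sphere of radius $j$ has at most $\lambda r$ vertices. Explore the ball of radius $j$. One of the vertices of this nonempty sphere must then reach distance $r$ in the graph of unexplored edges. By \eqref{eq:MF},
\[
\Gamma_{p_c}(3r)\leq\lambda r\,\Gamma_{p_c}(r)^2+C\lambda^{-1/2}r^{-1}.
\]
Taking $\lambda=1/(6A)$ with $A$ large gives $\Gamma_{p_c}(3^k)\leq A3^{-k}$ by induction.
\end{proof}

We need one further diagram. Estimates of this Hausdorff--Young type also appear in \cite{HutchTri}. Write $B(u,v)=\sum_w\tau(u,w)\tau(w,v)$, so that $B(u,v)\leq\nabla(u,v)$.

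\begin{lemma}\label{lem:diagram}
$\displaystyle\sum_{u,v}\tau(o,u)\tau(o,v)B(u,v)^2=\sum_vB(o,v)^3\leq\nabla(o,o)^2$.
\end{lemma}

\begin{proof}
The equality is the mass-transport principle, exchanging the roles of $o$ and $u$. For $p<p_c$, the matrix $T=(\tau_p(u,v))$ is a bounded self-adjoint operator on $\ell^2(V)$. Its quadratic form at $f$ is the expected sum over clusters $K'$ of $|\sum_{v\in K'}f(v)|^2$. By considering isolated vertices we see that the spectrum of $T$ lies in $[(1-p)^{\deg o},\infty)$. Thus $z\mapsto T^z\one_o$ is entire and bounded on vertical strips. For real $t$ we have
\[
\|T^{3/2+it}\one_o\|_2^2=T^3(o,o)\qquad\text{and}\qquad\|T^{3+it}\one_o\|_\infty\leq\sup_v\|T^{3/2}\one_o\|_2\|T^{3/2}\one_v\|_2=T^3(o,o).
\]
Complex interpolation between $\ell^2$ and $\ell^\infty$ at $z=2$ gives $\|T^2\one_o\|_3\leq T^3(o,o)^{2/3}$. Now let $p\uparrow p_c$.
\end{proof}

\subsection{Derivative formulae}

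Let $\sW_{xy}$ be the event that either $x\conn y$ or both $x$ and $y$ lie in infinite clusters, and let $g_{xy}(p)=\bP_p(\sW_{xy})$. The following formula is classical on $\Z^d$ \cite{AKN}.

\begin{lemma}\label{lem:kappa}
The function $\kappa$ is continuously differentiable on $(0,1)$, with
\[
\kappa'(p)=-\frac1{2(1-p)}\sum_{z\sim o}\bigl(1-g_{oz}(p)\bigr).
\]
\end{lemma}

\begin{proof}
Let $h_n(v,\omega)=|K_v|^{-1}\one(|K_v|\leq n)$, which depends on finitely many edges. Russo's formula and the mass-transport principle give
\[
\frac d{dp}\bE_p[h_n(o,\omega)]=\frac12\sum_{e\ni o}\bE_p\sum_{v}\bigl[h_n(v,\omega\cup\{e\})-h_n(v,\omega\setminus\{e\})\bigr].
\]
The inner sum is the change in the number of clusters of size at most $n$ caused by opening $e=\{o,z\}$. It is at most $2$ in absolute value and converges to $-\one(\omega\setminus\{e\}\notin\sW_{oz})$, which has mean $-(1-g_{oz}(p))/(1-p)$. This proves the formula in integrated form.

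It remains to check that $g_{oz}$ is continuous. In the monotone coupling, a finite cluster of $\omega_p$ is almost surely unchanged by a small enough increase of $p$, which gives right-continuity. Left-continuity follows from that of $\tau_p(o,z)$ and of $\theta$. The latter holds at $p_c$ by \eqref{eq:MF} and above $p_c$ by \cite{HP}.
\end{proof}

\section{Derivation of the inequality}

This section uses neither unimodularity nor the triangle condition. We begin with a statement about deterministic sets.

\begin{lemma}\label{lem:flux}
Let $y\in H\subseteq V$, and suppose that for some $p>p_c$ the vertex $y$ is $\bP_p$-almost surely not connected to infinity within $H$. Then for every finite $A\subseteq V$,
\[
p_c\sum_{u\in H}\ \sum_{v\sim u,\ v\notin H\cup A}\tau^H_{p_c}(y,u)\geq1-\sum_{z\in A}\tau(y,z).
\]
\end{lemma}

\begin{proof}
For each finite set $S$ with $y\in S\subseteq H$, define
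\[
\varphi(S)=p_c\sum_{u\in S}\ \sum_{v\sim u,\ v\in H\setminus S}\tau^S_{p_c}(y,u),
\]
and let $m=\inf_S\varphi(S)$. The argument of \cite{DCT} shows that $m=0$. Indeed, consider percolation on $H$, fix a finite set $W\subseteq H$ containing $y$, and let $\mathcal S$ be the set of vertices not connected to $H\setminus W$. Russo's formula and conditioning on $\mathcal S$ give
\[
\frac d{ds}\bP_s(y\notin\mathcal S)=\frac1{1-s}\,\bE_s\Bigl[\one(y\in\mathcal S)\sum_{u\in\mathcal S}\ \sum_{v\sim u,\ v\in H\setminus\mathcal S}\tau_s^{\mathcal S}(y,u)\Bigr]\geq m\,\bP_s(y\in\mathcal S)
\]
for $p_c\leq s<1$. Integrating and letting $W\uparrow H$, we find that $y$ is connected to infinity in $H$ with $\bP_p$-probability at least $1-e^{-m(p-p_c)}$. Hence $m=0$.

Now fix a finite set $S$ as above and let $s<p_c$. An open simple path from $y$ to a vertex $w\notin S$ either visits $A$, or first leaves $S$ along an edge $(u,v)$ with $v\notin S\cup A$. Applying the BK inequality and summing over $w$ yields
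\[
\chi(s)-|S|\leq\chi(s)\Bigl[\sum_{z\in A}\tau(y,z)+p_c\sum_{u\in S}\ \sum_{v\sim u,\ v\notin S\cup A}\tau^S_{p_c}(y,u)\Bigr].
\]
Letting $s\uparrow p_c$ shows that the bracket is at least $1$. In the double sum, the terms with $v\in H$ contribute at most $\varphi(S)$, and the remaining terms contribute at most the left hand side of the claimed inequality. Taking the infimum over $S$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $H$ be the random set of vertices whose clusters are finite. Changing the states of finitely many edges with both endpoints in $H$ does not change $H$. Consequently, conditional on $H$, these edges form a Bernoulli-$p$ percolation on $H$, and this percolation has no infinite clusters. Lemma~\ref{lem:flux} with $A=\Lambda\setminus H$, together with $\tau^H_{p_c}\leq\tau^H_p$, gives
\[
p_c\,\bE_p\bigl[N^\Lambda_y\mid H\bigr]\one(y\in H)\geq1-\sum_{z\in\Lambda\setminus H}\tau(y,z)
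\]
on the event that $y\in H$. If $y\notin H$ then $y\in\Lambda\setminus H$, so that the right hand side is at most $0$ and the inequality remains true. Multiply by $\one(x\notin H)$ and take expectations.
\end{proof}

\section{Analysis of the percolation free energy}

We now assume the hypotheses of Theorem~\ref{thm:perc} and write $\eps=p-p_c$. By Lemma~\ref{lem:kappa}, our task is to expand $g_{xy}$ to second order in $\eps$. Constants and error terms may depend on $G$ and on the distinct vertices $x$ and $y$.

When $p>p_c$ we work in the monotone coupling and call an edge $e$ \textbf{new} if $p_c<U_e\leq p$. Let $\sC_k$ be the event that $x$ and $y$ are joined by a path in $\omega_p$ having at most $k$ new edges, and define
\[
R_{xy}(p)=\P\bigl(\{\omega_p\in\sW_{xy}\}\setminus\sC_2\bigr),\qquad\text{so that}\qquad g_{xy}(p)=\P(\sC_2)+R_{xy}(p).
\]
We will see that $\P(\sC_2)$ continues the subcritical function $g_{xy}$ to second order, and that $R_{xy}$ carries the singularity.

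\subsection{The regular part}

\begin{prop}\label{prop:regular}
There is a polynomial $q_{xy}$ of degree at most two such that
\[
g_{xy}(p)=\begin{cases}q_{xy}(p)+o(\eps^2)&\text{as }p\uparrow p_c,\\ q_{xy}(p)+R_{xy}(p)+o(\eps^2)&\text{as }p\downarrow p_c.\end{cases}
\]
\end{prop}

\begin{proof}
Say that distinct edges $e,f$ are \textbf{in series} if, with the states of all other edges held fixed, $x\conn y$ holds exactly when both are open. Say that they are \textbf{in parallel} if it holds exactly when at least one is open. These events do not depend on the states of $e$ and $f$. Put
\begin{gather*}
a(p)=\sum_e\bP_p(e\text{ is pivotal for }x\conn y),\\
S(p)=\sum_{\{e,f\}}\bP_p(e,f\text{ are in series}),\qquad Q(p)=\sum_{\{e,f\}}\bP_p(e,f\text{ are in parallel}).
\end{gather*}

We first dominate these series for $p\leq p_c$. By the BK inequality, the terms of $a$ and $S$ are bounded by
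\[
\tau(x,e^-)\tau(e^+,y)\qquad\text{and}\qquad\tau(x,e^-)\tau(e^+,f^-)\tau(f^+,y)
\]
respectively, summed over the possible orders and orientations. If $e$ and $f$ are in parallel then, once both are closed, $K_x$ and $K_y$ are distinct and the edges can be oriented so that $e^-,f^-\in K_x$ and $e^+,f^+\in K_y$. The tree-graph argument of \cite{AN} bounds the probability of this by
\[
\sum_{u,v}\tau(x,u)\tau(u,e^-)\tau(u,f^-)\,\tau(y,v)\tau(v,e^+)\tau(v,f^+).
\]
All three bounds are summable over the edges, by \eqref{eq:shift}, the triangle condition and Lemma~\ref{lem:diagram}. They hold equally for percolation on any finite subgraph.

On a finite subgraph, Russo's formula shows that the first and second derivatives of the connection probability are the analogues of $a$ and $2(S-Q)$. We apply Taylor's formula there and pass to the limit along an exhaustion of $G$, using dominated convergence. Since $g_{xy}(p)=\tau_p(x,y)$ for $p\leq p_c$, this gives
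\[
g_{xy}(p)=\tau(x,y)+a(p_c)\eps+2\int_p^{p_c}(s-p)\bigl(S(s)-Q(s)\bigr)\,ds\qquad\text{for }p\leq p_c.
\]
Each term of $S$ and of $Q$ is left-continuous, because a finite path that is open in $\omega_s$ is almost surely open in $\omega_{s'}$ for some $s'<s$. So $S$ and $Q$ are left-continuous at $p_c$, and the first claim holds with
\[
q_{xy}(p)=\tau(x,y)+a(p_c)\eps+\bigl(S(p_c)-Q(p_c)\bigr)\eps^2.
\]

Now let $p>p_c$. In $\omega_{p_c}$, let $M_1$ be the number of closed pivotal edges and $M_2$ the number of pairs of closed edges in series. Two closed edges are both pivotal precisely when they are in parallel, so
\[
\E M_1=(1-p_c)a(p_c),\qquad\E\binom{M_1}2=(1-p_c)^2Q(p_c),\qquad\E M_2=(1-p_c)^2S(p_c).
\]
Given $\omega_{p_c}$, the closed edges are new independently with probability $t=\eps/(1-p_c)$. Since $0\leq(1-t)^n-1+nt\leq\binom n2t^2$, dominated convergence gives
\[
\P(\sC_1\setminus\sC_0)=\E\bigl[1-(1-t)^{M_1}\bigr]=a(p_c)\eps-Q(p_c)\eps^2+o(\eps^2).
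\]
The event $\sC_2\setminus\sC_1$ occurs precisely when one of the $M_2$ pairs consists of new edges and none of the $M_1$ pivotal edges is new. Its conditional probability divided by $t^2$ is at most $M_2$ and converges to $M_2$. Hence $\P(\sC_2\setminus\sC_1)=S(p_c)\eps^2+o(\eps^2)$. Adding these estimates to $\P(\sC_0)=\tau(x,y)$ gives $\P(\sC_2)=q_{xy}(p)+o(\eps^2)$.
\end{proof}

\subsection{The singular part: upper bound}

\begin{prop}\label{prop:upper}
$R_{xy}(p)\leq C\eps^2$ for all $p>p_c$.
\end{prop}

\begin{proof}
Let $\ell=\lceil1/\eps\rceil$, so that $(p/p_c)^{2\ell}$ is bounded. Suppose that $\omega_p\in\sW_{xy}$ but that $\sC_2$ fails.

If $d_p(x,y)\leq2\ell$, a geodesic from $x$ to $y$ contains two new edges $e$ and $f$. These cut it into three disjoint paths of length at most $2\ell$ that avoid $e$ and $f$. By the BK inequality and \eqref{eq:thin}, this case has probability at most
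\[
C\eps^2\sum_{e,f}\tau(x,e^-)\tau(e^+,f^-)\tau(f^+,y)\leq C'\eps^2.
\]

Otherwise the $d_p$-balls of radius $\ell$ about $x$ and $y$ are disjoint, and each contains a vertex at distance $\ell$ from its centre. Condition on the ball about $x$. The edges with no endpoint in this ball remain independent with parameter $p$, and $y$ reaches distance $\ell$ in the graph that they form. This case therefore has probability at most $\Gamma_p(\ell)^2$, which is $O(\eps^2)$ by Lemma~\ref{lem:KN}.
\end{proof}

\subsection{The singular part: lower bound}

We first show that the connections counted by $F^\Lambda_{xy}$ are almost disjoint from those counted by the regular part. Let $E(\Lambda)$ be the set of edges with both endpoints in $\Lambda$, and set
\[
\rho_{xy}(\Lambda)=\sum_{f\notin E(\Lambda)}B(x,f^-)\,\tau(f^+,y),
\]
the sum being over oriented edges. By \eqref{eq:shift} and the triangle condition this is the tail of a convergent series, so $\rho_{xy}(\Lambda)\to0$ as $\Lambda\uparrow V$.

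\begin{lemma}\label{lem:separate}
For each fixed finite set $\Lambda$, as $p\downarrow p_c$,
\[
R_{xy}(p)\geq(1-o(1))\int_{p_c}^pF^\Lambda_{xy}(s)\,ds-\eps\,\theta(p)\,\rho_{xy}(\Lambda)-o(\eps^2).
\]
\end{lemma}

\begin{proof}
For an oriented edge $e$ with $e^+\notin\Lambda$, let $\omega^e=\omega_{U_e}\setminus\{e\}$ be the configuration just before $e$ opens. Let $\sD_e$ be the event that $e$ is new and that, in $\omega^e$, the vertices $x$ and $e^+$ lie in infinite clusters while $K_y$ is finite and contains $e^-$. On this event $U_e$ is the first parameter at which $y$ lies in an infinite cluster. The events $\sD_e$ are therefore almost surely disjoint, and their union $\sD$ satisfies
\[
\P(\sD)=\int_{p_c}^p\frac{F^\Lambda_{xy}(s)}{1-s}\,ds\geq\int_{p_c}^pF^\Lambda_{xy}(s)\,ds.
\]
On $\sD$ we have $\omega_p\in\sW_{xy}$, and $\sC_0$ fails because $\omega_{p_c}\subseteq\omega^e$. It remains to bound the intersections of $\sD$ with $\sC_2\setminus\sC_1$ and with $\sC_1$.

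On $\sD\cap(\sC_2\setminus\sC_1)$ there are two new edges $f,f'$ that are in series in $\omega_{p_c}$. Moreover, either $x$ or one of the endpoints of these edges lies in an infinite cluster of $\omega_p\setminus\{f,f'\}$. Thus
\[
\P\bigl(\sD\cap(\sC_2\setminus\sC_1)\bigr)\leq\eps^2\sum_{\{f,f'\}}\min\bigl\{\bP_{p_c}(f,f'\text{ are in series}),\,5\theta(p)\bigr\}=o(\eps^2),
\]
since $S(p_c)<\infty$ and $\theta(p)\to0$.

On $\sD_e\cap\sC_1$ there is a new oriented edge $f$ together with simple paths $\gamma_1$ from $x$ to $f^-$ and $\gamma_2$ from $f^+$ to $y$, both open in $\omega_{p_c}$. Since $x\nconn y$ in $\omega^e$, the edge $f$ is closed in $\omega^e$. We distinguish two cases.

If $f\in E(\Lambda)$ then $f\neq e$, and so $U_e<U_f\leq p$. The event $\sD_e$ is determined by $U_e$ and $\omega^e$. Given these, an edge other than $e$ that is closed in $\omega^e$ has its label uniform on $(U_e,1]$. Summing over $e$ and $f$, this case has probability at most
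\[
\frac{|E(\Lambda)|\,\eps}{1-p}\,\P(\sD)=o(1)\,\P(\sD).
\]

If $f\notin E(\Lambda)$, take an infinite simple path from $x$ in $\omega^e$ and let $w$ be its last vertex on $\gamma_1$. Neither this path nor $\gamma_1$ meets $\gamma_2$, which lies in the finite cluster of $y$ in $\omega^e$. Hence the connections $x\conn w$, $w\conn f^-$ and $f^+\conn y$ in $\omega_{p_c}$ and the connection $w\conn\infty$ in $\omega_p$ have disjoint witnesses, none of which uses $f$. The edge $f$ is new with probability $\eps$, independently of the other labels. By the BK inequality, this case has probability at most $\eps\,\theta(p)\rho_{xy}(\Lambda)$.
\end{proof}

Next we evaluate the right hand side of \eqref{eq:main} near $p_c$.

\begin{lemma}\label{lem:far}
For every finite set $\Lambda$ containing $y$,
\[
\liminf_{p\downarrow p_c}\frac{p_c\,F^\Lambda_{xy}(p)}{\theta(p)}\geq1-\nabla(x,y).
\]
\end{lemma}

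\begin{proof}
By Proposition~\ref{prop:main}, it suffices to prove for each fixed $z$ that
\begin{equation}\label{eq:IIC}
\limsup_{p\downarrow p_c}\frac{\bP_p(x\conn\infty,\ z\conn\infty)}{\theta(p)}\leq B(x,z).
\end{equation}
Fix $\ell\geq1$, and let $\gamma$ and $\gamma'$ be infinite open simple paths from $x$ and $z$. If $\gamma'$ does not meet $\gamma$ within $\ell$ steps, then $x\conn\infty$ and $|K_z|>\ell$ have disjoint witnesses. Otherwise let $w$ be the first vertex of $\gamma'$ on $\gamma$. If $\gamma$ takes more than $\ell$ steps to reach $w$, then $z\conn\infty$ and $|K_x|>\ell$ have disjoint witnesses. In the remaining case $w$ is joined to $x$ and to $z$ by paths of length at most $\ell$, and to infinity, all disjointly. The BK inequality gives
\[
\frac{\bP_p(x\conn\infty,\ z\conn\infty)}{\theta(p)}\leq2\bP_p(|K|>\ell)+\sum_w\P\bigl(d_p(x,w)\leq\ell\bigr)\P\bigl(d_p(w,z)\leq\ell\bigr).
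\]
The right hand side is a polynomial in $p$. Letting $p\downarrow p_c$ and then $\ell\to\infty$ proves \eqref{eq:IIC}, since $\theta(p_c)=0$.
\end{proof}

\begin{prop}\label{prop:lower}
$\displaystyle\liminf_{p\downarrow p_c}\eps^{-2}\sum_{z\sim o}R_{oz}(p)>0$.
\end{prop}

\begin{proof}
Fix $x$ and $y$ with $\nabla(x,y)\leq1/2$, and a simple path $x=x_0,x_1,\dots,x_k=y$. As in \cite{AN}, we pass from this distant pair to a pair of neighbours by a local modification.

On the event $\{x\conn\infty,\ y\nconn\infty\}$ there is a last index $i<k$ with $x_i\conn\infty$. Changing the states of the edges of the path between $x_{i+1}$ and $y$ affects only finite clusters, and so alters neither $i$ nor the set of vertices in infinite clusters. Once all of these edges have been opened, the cluster of $x_{i+1}$ contains the former cluster of $y$. It follows that, for every finite $\Lambda$ and every $s>p_c$,
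\[
\sum_{i=0}^{k-1}F^\Lambda_{x_ix_{i+1}}(s)\geq p_c^k\,F^\Lambda_{xy}(s).
\]

Let $\Lambda$ contain $y$. By Lemma~\ref{lem:far} and the bound $\theta(s)\geq s-p_c$, the integral of $F^\Lambda_{xy}$ over $[p_c,p]$ is at least $(1/4-o(1))\eps^2$. We apply Lemma~\ref{lem:separate} to each pair $(x_i,x_{i+1})$ and use \eqref{eq:MF} to obtain
\[
\liminf_{p\downarrow p_c}\eps^{-2}\sum_{i=0}^{k-1}R_{x_ix_{i+1}}(p)\geq\frac{p_c^k}4-C\sum_{i=0}^{k-1}\rho_{x_ix_{i+1}}(\Lambda).
\]
Neither the left hand side nor $C$ depends on $\Lambda$, so we may let $\Lambda\uparrow V$ to remove the last term. By transitivity, each $R_{x_ix_{i+1}}$ equals $R_{oz}$ for some neighbour $z$ of $o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Let $P$ be the polynomial with $P(p_c)=\kappa(p_c)$ whose derivative is the second-order Taylor polynomial at $p_c$ of $-\frac1{2(1-p)}\sum_{z\sim o}(1-q_{oz}(p))$. By Lemma~\ref{lem:kappa} and Proposition~\ref{prop:regular}, $\kappa'(p)-P'(p)=o(\eps^2)$ as $p\uparrow p_c$, while
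\[
\kappa'(p)-P'(p)=\frac1{2(1-p)}\sum_{z\sim o}R_{oz}(p)+o(\eps^2)\qquad\text{as }p\downarrow p_c.
\]
By Propositions~\ref{prop:upper} and~\ref{prop:lower}, the right hand side lies between two positive multiples of $\eps^2$ for small $\eps$. Items 1 and 2 follow by integration. Since $\kappa'-P'=O(\eps^2)$, the function $\kappa'$ is differentiable at $p_c$. If $\kappa'''(p_c)$ existed, then $\kappa$ would agree with a single cubic polynomial up to $o(|\eps|^3)$ on both sides of $p_c$. This polynomial would equal $P$ by item 1, contradicting item 2.
\end{proof}

\section{Analysis of the Ising free energy}

Let $d\geq5$ and $\eps=\beta-\beta_c$. We write $\av{\cdot}_\beta$ for the plus state on $\Z^d$, $m(\beta)=\av{\sigma_o}_\beta$, $\av{X;Y}$ for a covariance, and $\sigma_e$ for the product of the spins at the ends of an edge $e$. In this section $\tau(x,y)=\av{\sigma_x\sigma_y}_{\beta_c}$ and $B(x,y)=\sum_z\tau(x,z)\tau(z,y)$. The convex function $\psi$ has right derivative $d\,\av{\sigma_e}_\beta$.

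Besides the Griffiths, GHS and Lebowitz inequalities we use two known results. The first is that
\begin{equation}\label{eq:mag}
c\eps\leq m(\beta)^2\leq C\eps\qquad\text{for small }\eps\geq0,
\end{equation}
by \cite{ABF} and \cite{AF} respectively. In particular, the plus and free states agree for $\beta\leq\beta_c$. The second is that
\begin{equation}\label{eq:bubble}
\sup_{\beta\geq\beta_c}\sum_z\av{\sigma_o;\sigma_z}_\beta^2<\infty.
\end{equation}
This follows from the infrared bound \cite{FSS} in a positive field, by Plancherel's identity and Fatou's lemma as the field decreases to $0$. It implies that $B(x,y)$ is finite and tends to $0$ as $|x-y|\to\infty$.

\subsection{Random current formulae}

We collect some standard consequences of the switching lemma; see \cite{Aizenman,AG,AF}. Consider the zero-field Ising model on a finite graph $W$ with positive couplings. Let $\bP^{xy,\emptyset}$ be the law of the sum of two independent currents with sources $\{x\}\triangle\{y\}$ and $\emptyset$, and let $\cC(A)$ be the set of vertices connected to $A$ in this sum. Then
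\begin{align}
\av{\sigma_x\sigma_y}_W\,\bP^{xy,\emptyset}(x\conn z)&=\av{\sigma_x\sigma_z}_W\av{\sigma_z\sigma_y}_W,\label{eq:RC1}\\
\av{\sigma_x\sigma_y}_W\,\bP^{xy,\emptyset}(x\nconn A)&=\bE^{\emptyset,\emptyset}\bigl[\av{\sigma_x\sigma_y}_{W\setminus\cC(A)}\bigr],\label{eq:RC2}
\end{align}
where a correlation involving a deleted vertex is $0$. The first identity is the switching lemma, and the second follows by conditioning on $\cC(A)$. With Griffiths' inequality and a union bound they give
\begin{equation}\label{eq:deplete}
\av{\sigma_x\sigma_y}_{W\setminus A}\geq\av{\sigma_x\sigma_y}_W-\sum_{z\in A}\av{\sigma_x\sigma_z}_W\av{\sigma_z\sigma_y}_W.
\end{equation}
We encode plus boundary conditions on $V_n$ by identifying the exterior of $V_n$ to a single vertex $\partial$. Taking $A=\{\partial\}$ in \eqref{eq:RC2} and using \eqref{eq:RC1}, we obtain for any positive couplings that
\begin{equation}\label{eq:plus}
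\av{\sigma_x;\sigma_y}^+_{V_n}=\bE^{\emptyset,\emptyset}\bigl[\av{\sigma_x\sigma_y}_{V_n\setminus\cC(\partial)}\bigr]\qquad\text{and}\qquad\bP^{\emptyset,\emptyset}\bigl(z\in\cC(\partial)\bigr)=\bigl(\av{\sigma_z}^+_{V_n}\bigr)^2.
\end{equation}

Finally, we need the following form of the Simon--Lieb inequality: for finite $W\subseteq\Z^d$ and $\beta\geq\beta_c$,
\begin{equation}\label{eq:resolvent}
\av{\sigma_x\sigma_y}_{W,\beta}\leq\av{\sigma_x\sigma_y}_{W,\beta_c}+\eps\sum_{u}\sum_{v\sim u}\av{\sigma_x\sigma_u}_{W,\beta_c}\av{\sigma_v\sigma_y}_{W,\beta}.
\end{equation}
To prove it, split each edge into an old edge of coupling $\beta_c$ and a new edge of coupling $\eps$. Take one current on all edges with sources $\{x\}\triangle\{y\}$, and one sourceless current on the old edges. By the switching lemma for nested graphs \cite[Lemma 2.2]{ADS}, the difference of the two correlations is the normalised weight of pairs in which $x$ and $y$ are not connected through old edges. In such a pair, some new edge $(u,v)$ carries an odd current and has $u$ connected to $x$ through old edges. Changing the parity on this edge produces a factor $\tanh\eps\leq\eps$ and adds sources at $u$ and $v$. Switching the sources $x$ and $u$ to the second current then gives the corresponding term of \eqref{eq:resolvent}.

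\subsection{The jump of the specific heat}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Fix an edge $e=\{u,v\}$ and let $D=\sum_f\av{\sigma_e;\sigma_f}_{\beta_c}$, which does not depend on $e$. By integration, it suffices to show that $D<\infty$ and that the quotient
\[
\frac{\av{\sigma_e}_\beta-\av{\sigma_e}_{\beta_c}}{\eps}
\]
converges to $D$ as $\eps\uparrow0$, and lies in $[D+c,D+C]$ for small $\eps>0$.

\medskip
\emph{The left derivative.} For $\beta\leq\beta_c$ and free boundary conditions, the Griffiths and Lebowitz inequalities give
\[
0\leq\av{\sigma_e;\sigma_f}_{V_n,\beta}\leq\tau(u,f^-)\tau(v,f^+)+\tau(u,f^+)\tau(v,f^-).
\]
This is summable over $f$ by \eqref{eq:bubble}, as in \cite{Sokal}. By dominated convergence,
\[
\av{\sigma_e}_{\beta_c}-\av{\sigma_e}_\beta=\int_\beta^{\beta_c}\sum_f\av{\sigma_e;\sigma_f}_s\,ds,
\]
and the integrand tends to $D<\infty$ as $s\uparrow\beta_c$ because the free state is left-continuous.

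\medskip
\emph{The upper bound.} Let $\eps>0$. Insert \eqref{eq:resolvent} into the first identity of \eqref{eq:plus}, bound the critical correlations by $\tau$, and use that identity again. Since $\av{\sigma_b;\sigma_v}^+_{V_n}\leq\av{\sigma_b;\sigma_v}_\beta$ by the GHS inequality, letting $n\to\infty$ gives
\[
\av{\sigma_e}_\beta-m(\beta)^2\leq\tau(u,v)+\eps\sum_a\sum_{b\sim a}\tau(u,a)\av{\sigma_b;\sigma_v}_\beta.
\]
The upper bound follows from Cauchy--Schwarz, \eqref{eq:bubble} and \eqref{eq:mag}.

\medskip
\emph{The lower bound.} Fix $x$ and $y$ with $B(x,y)\leq1/4$, and a simple path $\pi$ between them. Let $\Lambda$ be a finite set of edges containing $\pi$. Write $\av\cdot_{a,b}$ for the plus state with coupling $\beta_c+a$ on $\Lambda$ and $\beta_c+b$ elsewhere. We pass from $\av\cdot_{0,0}$ to $\av\cdot_{\eps,\eps}$ by way of $\av\cdot_{0,\eps}$.

For $0\leq a\leq\eps$, Griffiths' inequality places every correlation of $\av\cdot_{a,\eps}$ between its values at $\beta_c$ and at $\beta$. Since the plus state is right-continuous, for every edge $e$ we have
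\begin{equation}\label{eq:near}
\av{\sigma_e}_{\eps,\eps}-\av{\sigma_e}_{0,\eps}=\int_0^\eps\sum_{f\in\Lambda}\av{\sigma_e;\sigma_f}_{a,\eps}\,da=\eps\sum_{f\in\Lambda}\av{\sigma_e;\sigma_f}_{\beta_c}+o(\eps).
\end{equation}
This is the regular part.

We turn to the edges outside $\Lambda$, writing $m=m(\beta)$. The GHS inequality gives $\av{\sigma_z;\sigma_f}_{a,\eps}\leq2m$, and hence
\[
(1-2|\Lambda|\eps)\,m\leq\av{\sigma_z}_{0,\eps}\leq m\qquad\text{for every }z.
\]
Apply \eqref{eq:plus} with the couplings of $\av\cdot_{0,\eps}$. Inside the expectation, lower all couplings to $\beta_c$ and apply \eqref{eq:deplete}. Letting $n\to\infty$ by dominated convergence, we get $\av{\sigma_x;\sigma_y}_{0,\eps}\geq\tau(x,y)-m^2B(x,y)$. Therefore, for all sufficiently small $\eps$,
\begin{equation}\label{eq:farIsing}
\av{\sigma_x\sigma_y}_{0,\eps}-\av{\sigma_x\sigma_y}_{0,0}\geq m^2\bigl[(1-2|\Lambda|\eps)^2-B(x,y)\bigr]\geq\frac{m^2}2.
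\end{equation}
This plays the role of Lemma~\ref{lem:far}.

To pass to neighbouring vertices we use the random cluster representation \cite{GrimmettFK}. The wired measures on $V_n$ corresponding to $\av\cdot_{0,0}$ and $\av\cdot_{0,\eps}$ are stochastically ordered. Couple their restrictions to the complement of $\pi$ monotonically, and let $\xi\leq\xi'$ be the induced partitions of the vertices of $\pi$. The conditional laws on $\pi$ are the random cluster measures $\phi^\xi$ and $\phi^{\xi'}$ on this path, both with coupling $\beta_c$. Let $\Phi(\xi)$ be the $\phi^\xi$-expected number of edges of $\pi$ whose endpoints are connected, allowing connections through $\xi$.

We claim that $\Phi$ is strictly increasing. Suppose that two blocks $X$ and $Y$ of $\xi$ are merged in $\xi'$. Choose a segment of $\pi$ that joins $X$ to $Y$ and has no interior vertex in $X\cup Y$. Open all edges of the segment except the one touching $Y$, and close all other edges of $\pi$. The endpoints of the excepted edge are then connected through $\xi'$ but not through $\xi$. This configuration has positive $\phi^\xi$-probability, and $\phi^{\xi'}$ dominates $\phi^\xi$, so the claim follows.

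As there are finitely many partitions, $\Phi(\xi')-\Phi(\xi)\geq c_\pi\one(\xi\neq\xi')$ for some $c_\pi>0$ depending only on $\pi$ and $\beta_c$. On the other hand, the two probabilities that $x\conn y$ differ by at most $\P(\xi\neq\xi')$. Letting $n\to\infty$ and using \eqref{eq:farIsing} and \eqref{eq:mag}, we find that
\[
\sum_{e\in\pi}\bigl[\av{\sigma_e}_{0,\eps}-\av{\sigma_e}_{0,0}\bigr]\geq\frac{c_\pi m^2}2\geq c'\eps
\]
for small $\eps$, where $c'>0$ does not depend on $\Lambda$. Add \eqref{eq:near} for each $e\in\pi$, divide by $\eps$, let $\eps\downarrow0$, and finally let $\Lambda$ exhaust the edges of $\Z^d$. By the symmetry of the lattice,
\[
\liminf_{\eps\downarrow0}\frac{\av{\sigma_e}_\beta-\av{\sigma_e}_{\beta_c}}\eps\geq D+\frac{c'}{|\pi|}.\qedhere
\]
\end{proof}

\end{document}
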